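\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\RACG}{RACG}
\DeclareMathOperator{\Link}{Link}
\DeclareMathOperator{\Star}{Star}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Spec}{\mathcal{D}}

\title{Locally connected boundaries of CAT(0) groups\\ need not be unique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a one-ended right-angled Coxeter group that acts geometrically on infinitely many CAT(0) cube complexes with pairwise non-homeomorphic boundaries, although all of its boundaries are locally connected and it does not split over a small subgroup. This answers a question of Ruane and two questions of Wise.
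\end{abstract}

\section{Introduction}

By a \emph{boundary} of a group we mean the visual boundary of a CAT(0) space on which the group acts geometrically. All boundaries of a hyperbolic group are homeomorphic. The same is true for the product of a hyperbolic group with $\ZZ^n$ \cite{BR}, and for groups with isolated flats \cite{HK}.

In \cite{CK00}, Croke and Kleiner found a group with two non-homeomorphic boundaries. It has in fact uncountably many \cite{Wil}, and further examples appear in \cite{Moo08,Moo10}. The Croke--Kleiner group splits over $\ZZ^2$, its boundaries are not locally connected, and the deformation that changes the boundary turns squares into rhombi. The following questions, from the problem list \cite{Kap}, ask whether these three features are essential.
\begin{itemize}
\item (Ruane) If a one-ended group has a locally connected boundary, is its boundary unique?
\item (Wise) If a CAT(0) group does not split over a small subgroup, is its boundary unique?
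\item (Wise) If a group acts geometrically on two CAT(0) cube complexes, are their boundaries homeomorphic?
\end{itemize}

In \cite{CM}, Camp and Mihalik point out that no group was known to have two non-homeomorphic boundaries of which even one is locally connected. In \cite{Qin13} (see also the discussion in \cite{FFH}), Qing shows that changing the edge lengths of the cubical Croke--Kleiner complex does not change the homeomorphism type of its boundary. For right-angled Coxeter groups, \emph{equivariant} forms of uniqueness are known to fail \cite{Yam,Qin14}, and \cite{Qin14} asks whether the boundaries of such a group are at least abstractly homeomorphic.

In this paper we answer all of these questions in the negative, with a single group. A group is \emph{small} if it has no non-abelian free subgroup.

\begin{theorem}\label{main}
There is a one-ended irreducible right-angled Coxeter group $W$ on $25$ generators with the following properties.
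\begin{enumerate}
\item Every boundary of $W$ is locally connected.
\item No finite index subgroup of $W$ splits over a small subgroup.
\item $W$ acts geometrically on infinitely many CAT(0) cube complexes with pairwise non-homeomorphic boundaries. Altogether, it has continuum many boundaries up to homeomorphism.
\end{enumerate}
\end{theorem}

The cube complexes are built from unit cubes and carry the usual metric. Properties 1--3 pass to finite index subgroups, so there are torsion-free examples as well.

The group is explicit. Let $\Gamma$ be the 1-skeleton of the icosahedron and let $I$ be its vertex set. For $s\in I$, let $\Link(s)$ be the 5-cycle of neighbors of $s$ in $\Gamma$, and let $\Star(s)=\Link(s)\cup\{s\}$. Fix $s_0\in I$ and $m\ge2$. For each $s\in I$, add to $\Gamma$ a new clique $R_s$ and join each of its vertices to all of $\Star(s)$. Here $R_{s_0}$ has $m$ vertices, and every other $R_s$ has one. Call the resulting graph $\Delta_m$, and let $W_m=\RACG(\Delta_m)$ be its right-angled Coxeter group.

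Given $\ell=(\ell_1,\dots,\ell_m)$ with $0<\ell_1\le\dots\le\ell_m$, let $X_\ell$ be the Davis complex of $W_m$ with its cubes metrized as Euclidean boxes: edges labelled by the $i$-th vertex of $R_{s_0}$ have length $\ell_i$, and all other edges have length $1$. The links do not depend on $\ell$, so $X_\ell$ is CAT(0), and $W_m$ acts on it geometrically. The group in Theorem \ref{main} is $W_2$. Its third property comes from the following classification.

\begin{theorem}\label{classification}
The boundaries $\partial X_\ell$ and $\partial X_{\ell'}$ are homeomorphic if and only if $\ell=\ell'$.
\end{theorem}

The proof starts from an idea of Beeker and Lazarovich \cite{BL}. They study a boundary through the circles at infinity of surface hyperplanes, any two of which meet in at most two points. For a hyperbolic group, the way these circles cross and separate determines the boundary, by a limit argument. We use such circles in the opposite direction. The space $\partial X_\ell$ contains a dense union of 2-spheres glued along hyperplane circles, and we show that every homeomorphism respects this pattern. The pattern is the same for all $\ell$, but its limits are not. The circles provide integer coordinates in certain product regions $Y\times\RR$, and the limits of their crossing points compare these coordinates with distances in $Y$.

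Three other ingredients come from earlier work. Recognizing spheres in a boundary through separation by circles goes back to the topologically rigid hyperbolic groups of Kapovich and Kleiner \cite{KK}. The dependence of slopes in $Y\times\RR$ on the action is behind the equivariant results of Bowers and Ruane \cite{BR} and of Croke and Kleiner \cite{CK02}. Local connectivity will follow from a criterion of Camp and Mihalik \cite{CM}, which builds on \cite{MRT}.

Our argument uses a splitting over virtual surface groups, and so it leaves the following open.

\begin{question}
Suppose that no finite index subgroup of a CAT(0) group $G$ splits. Is the boundary of $G$ unique?
\end{question}

\section{A small library}

We refer to \cite{BH} for CAT(0) geometry and to \cite{Dav} for Davis complexes. Recall that the subcomplex associated to a special subgroup is convex. If $A$ is a closed convex subset of a proper CAT(0) space $X$, then $A\cup\partial A$ is a closed subspace of $X\cup\partial X$, and the ray from a point of $A$ to a point of $\partial A$ stays in $A$. Throughout this section, $W=W_m$ and $X=X_\ell$.

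\subsection{Pages}

The subgroup $K=\langle I\rangle$ of $W$ is the reflection group of the compact right-angled dodecahedron in $\HH^3$. Its Davis complex $\Sigma\subset X$ is the cubulation dual to the tiling by dodecahedra. Thus there is a $K$-equivariant homeomorphism $\Sigma\to\HH^3$ that takes hyperplanes to mirrors, and it is a quasi-isometry. In particular $\Sigma$ is Gromov hyperbolic and $\partial\Sigma$ is a 2-sphere. Since $\Sigma$ is a manifold, its geodesics can be extended \cite[II.5.12]{BH}.

\begin{definition}
A \emph{page} is a $W$-translate of $\Sigma$. A \emph{sphere} will always mean the boundary of a page. Following \cite{BL}, the boundary of a hyperplane of a page is called an \emph{H-circle}. Two H-circles of a page \emph{cross} if their hyperplanes do.
\end{definition}

\begin{lemma}[Circles of one page]\label{page}
The H-circles of $\Sigma$ have the following properties.
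\begin{enumerate}
\item Two distinct H-circles are disjoint unless they cross. If they cross, then they share exactly two points, and each meets both complementary disks of the other.
\item Every non-empty open subset of $\partial\Sigma$ contains an H-circle.
\item Any two H-circles are joined by a finite sequence of H-circles in which consecutive terms cross.
\item Two crossing hyperplanes meet in a geodesic line $L$, which runs through the centers of a bi-infinite row of 3-cubes. No third H-circle contains both endpoints of $L$. The H-circles that separate these endpoints in $\partial\Sigma$ are those of the hyperplanes transverse to $L$ at the centers of the cubes. They are disjoint, and are nested in the order of the cubes.
\end{enumerate}
\end{lemma}

\begin{proof}
View the H-circles as round circles in $\partial\HH^3$. No two are tangent, because the product of the corresponding reflections would be a parabolic element of the cocompact group $K$. This gives (1).

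For (2), take a loxodromic element of $K$ whose attracting point lies in the given open set. As there are two disjoint H-circles, some H-circle misses the repelling point. Apply a high power of the element to it.

For (3), note that the twelve mirrors of a tile have the connected crossing graph $\Gamma$, and that adjacent tiles share a mirror.

For (4), recall that mirrors which meet are orthogonal, so no three contain a common line. An H-circle separates the endpoints of $L$ exactly when its mirror is transverse to the corresponding line in $\HH^3$. Such a mirror is orthogonal to both mirrors through the line, and hence to the line itself. Planes orthogonal to a common line have disjoint and nested circles.
\end{proof}

\subsection{Bindings and separation}

For $s\in I$ put $K_s=\langle\Star(s)\rangle$ and $F_s=\langle R_s\rangle$. The group $K_s$ is virtually a closed hyperbolic surface group, and its Davis complex $N_s$ is the carrier of a hyperplane of $\Sigma$. The Davis complex $P_s$ of $F_s$ is a box. It has sides $\ell_1,\dots,\ell_m$ if $s=s_0$, and it is a unit segment otherwise.

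\begin{definition}
A \emph{binding of type $s$} is a $W$-translate of the Davis complex $N_s\times P_s$ of $K_s\times F_s$. Pages and bindings together are called \emph{pieces}.
\end{definition}

The group $W$ is obtained from $K$ by amalgamating $K_s\times F_s$ along $K_s$, for every $s\in I$. Let $T$ be the Bass--Serre tree of this splitting. Its vertices $v$ correspond to the pieces $X_v$. An edge $e$ joins a page to a binding, and these intersect in the carrier $N_e$ of a hyperplane of the page. We write $\alpha_e=\partial N_e$. This H-circle is also the boundary of the binding.

The edges at a page correspond bijectively to its hyperplanes. The edges at a binding of type $s$ correspond bijectively to the vertices of $P_s$, so there are at least two of them.

For an oriented edge $e$, let $X_e^+$ be the union of the pieces on the side of $e$ to which it points, and let $X_e^-$ be the union of the other pieces. We call them the \emph{halves} of $e$. Each half contains a page.

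\begin{lemma}[H-circles separate]\label{halves}
The halves of $e$ are closed and convex, and $X_e^+\cap X_e^-=N_e$. Moreover,
\[
\partial X=\partial X_e^+\cup\partial X_e^-\qquad\text{and}\qquad \partial X_e^+\cap\partial X_e^-=\alpha_e .
\]
\end{lemma}

\begin{proof}
A cell of $X$ corresponds to a coset $w\langle J\rangle$, where $J$ is a clique of $\Delta_m$, possibly empty. If $J\subset I$, then the pieces containing the cell are the page $w\Sigma$ and some bindings adjacent to it. Otherwise $J$ meets a unique $R_s$ and lies in $\Star(s)\cup R_s$, and the cell is contained in exactly one piece. So the pieces cover $X$, and a cell that lies in both halves lies in both pieces at the ends of $e$. This proves $X_e^+\cap X_e^-=N_e$.

A geodesic can pass from one half to the other only through $N_e$, and it cannot return to the convex set $N_e$ after leaving it. Hence the halves are convex. For the same reason, a ray starting in $N_e$ lies in one of the halves, and it lies in both only if it lies in $N_e$. This gives the statement about boundaries.
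\end{proof}

\begin{corollary}\label{intersections}
Let $v,w$ be distinct vertices of $T$.
\begin{enumerate}
\item $\partial X_v\cap\partial X_w\subset\alpha_e$ for every edge $e$ of the segment $[v,w]$.
\item If $[v,w]$ has a page in its interior, then $\partial X_v\cap\partial X_w$ has at most two points.
\end{enumerate}
Consequently, the H-circles are exactly the infinite intersections of two distinct spheres, and $T$ is the graph of inclusions between H-circles and spheres.
\end{corollary}

\begin{proof}
Part (1) is immediate from Lemma \ref{halves}. For (2), apply (1) to the two edges at the interior page and use Lemma \ref{page}(1). If (2) does not apply, then either $v,w$ are adjacent, or they are two pages adjacent to one binding. In the second case the two spheres meet exactly in the circle of that binding, by (1). The last assertions follow.
\end{proof}

\subsection{Shadows}

We write $[o,\zeta)$ for the ray from $o\in X$ to $\zeta\in\partial X$.

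\begin{remark}\label{convergence}
Suppose that $z_k\in X$ and $\zeta_k\in\partial X$, that $d(o,z_k)\to\infty$, and that the distance from $z_k$ to $[o,\zeta_k)$ is bounded. Then $z_k\to\omega$ if and only if $\zeta_k\to\omega$. Indeed, by convexity of the metric, the distance between the points of $[o,z_k]$ and $[o,\zeta_k)$ at any fixed time tends to $0$.
\end{remark}

Say that a geodesic ray $\rho$ is \emph{normal} to $N_e$ if, for some $r>0$, the point of $N_e$ nearest to $\rho(r)$ is $\rho(0)$.

\begin{lemma}\label{shadow}
There is a constant $C$ with the following property. Let $e$ be an edge of $T$ at a page $\Sigma_1$, let $o$ be a point in the half of $e$ that does not contain $\Sigma_1$, and let $\rho$ be a ray in $\Sigma_1$ normal to $N_e$. Then every point of $\rho$ is within distance $C$ of $[o,\rho(\infty))$.
\end{lemma}

\begin{proof}
By \cite[II.2.4]{BH}, the ray $\rho$ makes an angle of at least $\pi/2$ with every segment in $N_e$ issuing from $\rho(0)$. Therefore
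\[
d(x,\rho(r))^2\ge d(x,\rho(0))^2+r^2\qquad\text{for all } x\in N_e,\ r\ge0 .
\]
It follows that $\rho(\infty)\notin\alpha_e$. It also follows that for every $x\in N_e$, the concatenation of $[x,\rho(0)]$ and $\rho$ is a $(\sqrt2,0)$-quasi-geodesic.

By Lemma \ref{halves}, the ray $[o,\rho(\infty))$ cannot stay in the half where it starts. So it passes through some $x\in N_e$, and from there on it is the ray $[x,\rho(\infty))\subset\Sigma_1$. All pages are isometric to the hyperbolic space $\Sigma$, so stability of quasi-geodesics provides $C$.
\end{proof}

\begin{corollary}\label{dense}
The union of the spheres is dense in $\partial X$.
\end{corollary}

\begin{proof}
Fix $o\in\Sigma$. Given $\omega\in\partial X-\partial\Sigma$, choose vertices $z_k\notin\Sigma$ of $X$ converging to $\omega$. Let $\Sigma_k$ be the page containing $z_k$, and let $e_k$ be the last edge of the path in $T$ from $\Sigma$ to $\Sigma_k$. After moving $z_k$ along one edge of $\Sigma_k$ if necessary, we have $z_k\notin N_{e_k}$. Extend the shortest segment from $N_{e_k}$ to $z_k$ to a ray $\rho_k$ in $\Sigma_k$. By Lemma \ref{shadow} and Remark \ref{convergence}, $\rho_k(\infty)\to\omega$.
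\end{proof}

\subsection{Books and bookmarks}\label{books}

Let $s,t\in I$ be adjacent. They have two common neighbors $u_1,u_2$ in $\Gamma$, and these are not adjacent. The special subgroup generated by $R_s\cup R_t\cup\{u_1,u_2,s,t\}$ is
\[
(F_s*F_t)\times\langle u_1,u_2\rangle\times\langle s,t\rangle .
\]
Its Davis complex is a convex subset $Y\times\RR\times[0,1]^2$ of $X$. Here $Y$, the Davis complex of $F_s*F_t$, is a tree of boxes. Every vertex of $Y$ is a cut point, at which one copy of $P_s$ meets one copy of $P_t$. We parametrize the factor $\RR$ so that the integers are the midpoints of its edges.

\begin{definition}
A \emph{book of type $\{s,t\}$} is a $W$-translate $B$ of the convex set $Y\times\RR\times\{(\frac12,\frac12)\}$. We identify $B$ with $Y\times\RR$. The endpoints $p^+,p^-$ of the factor $\RR$ are the \emph{poles} of $B$.
\end{definition}

For each vertex $y$ of $Y$, the line $L_y=\{y\}\times\RR$ lies in a page $\Sigma_y$, where it is the intersection of two hyperplanes. Conversely, two crossing hyperplanes of a page cross in a translate of a square $\langle s,t\rangle$. So any two crossing H-circles of a page meet in the poles of some book.

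For each of the boxes $P$ that make up $Y$, the set $P\times\RR$ lies in a binding. The pages adjacent to this binding are the $\Sigma_y$ with $y$ a vertex of $P$. The two boxes at a vertex $y$ give the bindings attached along the two hyperplanes through $L_y$. Thus the incidence tree of vertices and boxes of $Y$ maps locally injectively to $T$, and so it embeds as a subtree $T_B$.

\begin{lemma}\label{poles}
The vertices of $T_B$ are exactly the pieces whose boundary contains both poles of $B$.
\end{lemma}

\begin{proof}
By Corollary \ref{intersections}(1), these pieces span a subtree of $T$, and this subtree contains $T_B$. Every neighbor of a binding of $T_B$ is in $T_B$. By Lemma \ref{page}(4), a page of $T_B$ has only two neighbors whose circles contain both poles, and both are in $T_B$. So the two subtrees coincide.
\end{proof}

Fix a base vertex $y_0$ of $Y$ and put $o=(y_0,0)$. For $y\in Y$ let $|y|=d(y_0,y)$. If $y$ is a vertex, let $\|y\|$ be the number of boxes that $[y_0,y]$ traverses. This is half of the distance from $\Sigma_{y_0}$ to $\Sigma_y$ in $T$. The space $Y$ is quasi-isometric to the locally finite tree $T_B$, and $\partial Y$ is the space of ends of $T_B$.

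The boundary $\partial B$ is the suspension of $\partial Y$. We write its points other than the poles as pairs $(\xi,b)\in\partial Y\times\RR$, where $b$ is the slope. Thus
\begin{equation}\label{slope}
(y_k,r_k)\to(\xi,b)\quad\Longleftrightarrow\quad y_k\to\xi\ \text{ and }\ r_k/|y_k|\to b .
\end{equation}

Let $y\ne y_0$ be a vertex. One of the two hyperplanes of $\Sigma_y$ through $L_y$ corresponds to the first edge of the path in $T$ from $\Sigma_y$ to $\Sigma_{y_0}$. Call it \emph{inner}, and call the other one \emph{outer}. Let $\beta_y$ be the H-circle of the outer hyperplane. For $n\in\ZZ$, let $\gamma_{y,n}$ be the H-circle of the hyperplane of $\Sigma_y$ that is transverse to $L_y$ at $(y,n)$.

\begin{definition}
The \emph{bookmark} at $(y,n)$ is the pair of points $M(y,n)=\beta_y\cap\gamma_{y,n}$.
\end{definition}

\begin{lemma}\label{bookmark}
If $\zeta\in M(y,n)$, then $(y,n)$ is within distance $C+1$ of $[o,\zeta)$.
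\end{lemma}

\begin{proof}
The point $(y,n)$ is the center of a unit 3-cube of $\Sigma_y$. The hyperplanes of $\beta_y$ and $\gamma_{y,n}$ meet in a line through $(y,n)$, orthogonal to the inner hyperplane, and $\zeta$ is an endpoint of this line. Follow the line from $(y,n)$ towards $\zeta$. At distance $\frac12$ it leaves the carrier $N_e$ of the inner hyperplane, orthogonally through the center of a square. Near this point $\Sigma_y$ is Euclidean and $N_e$ is a half-space, so the remaining ray is normal to $N_e$. The edge $e$ separates $\Sigma_y$ from the page $\Sigma_{y_0}$, which contains $o$. Hence Lemma \ref{shadow} applies.
\end{proof}

\section{Proof of the main theorem}

\subsection{The strategy}

Let $X=X_\ell$ and $X'=X_{\ell'}$, and let $h:\partial X\to\partial X'$ be a homeomorphism. We do not assume that $h$ is equivariant. Primes denote objects associated to $X'$.

In Subsection \ref{recognize} we show that $h$ preserves spheres and H-circles. In Subsection \ref{measure} we deduce that it preserves bookmarks, and pass to the limit to compare distances in corresponding books. In Subsection \ref{decode} we recover $\ell$, which proves Theorem \ref{classification}. The remaining properties of the group are checked in Subsection \ref{finish}.

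\subsection{How to recognize a page}\label{recognize}

The next lemma is the reason for attaching a binding along every hyperplane of a page.

\begin{lemma}[No circle tears a page]\label{tear}
Let $S\subset\partial X$ be a sphere and let $c\subset\partial X$ be any subset homeomorphic to a circle. Then $S-c$ lies in a single component of $\partial X-c$.
\end{lemma}

\begin{proof}
If $c\not\subset S$, then $c\cap S$ is a compact subset of an arc, and $S-c$ is connected by Alexander duality. So suppose $c\subset S$, and let $U,V$ be the two components of $S-c$. Note that $S-V=\overline U$.

We first find an H-circle that meets both $U$ and $V$. By Lemma \ref{page}(2) and (3), there are H-circles $\alpha_0,\dots,\alpha_n$ in $S$, consecutive ones crossing, with $\alpha_0\subset U$ and $\alpha_n\subset V$. Let $\alpha_i$ be the first one that meets $V$. Then $i\ge1$ and $\alpha_{i-1}\subset\overline U$. The circle $\alpha_{i-1}$ meets both open disks of $S-\alpha_i$, and therefore so does $U$. Since $U$ is connected, it meets $\alpha_i$.

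By Corollary \ref{intersections}, there is a sphere $S_1$ with $S\cap S_1=\alpha_i$. Let $D$ be one of the open disks of $S_1-\alpha_i$. It is disjoint from $c$, and its closure contains $\alpha_i$. Hence $U\cup D\cup V$ is a connected subset of $\partial X-c$.
\end{proof}

\begin{lemma}\label{tree}
The map $h$ induces a bijection between the spheres of $\partial X$ and those of $\partial X'$, and a bijection between their H-circles. Hence it induces an isomorphism $h_*:T\to T'$ that takes pages to pages.
\end{lemma}

\begin{proof}
By Corollary \ref{intersections} and symmetry, it is enough to show that the image of a sphere $S$ is a sphere. In this proof, all edges, halves and pieces are those of $X'$, and we omit their primes.

Let $e$ be an edge. By Lemma \ref{tear}, the non-empty set $h(S)-\alpha_e$ lies in one component of $\partial X'-\alpha_e$. By Lemma \ref{halves}, $h(S)$ is therefore contained in the boundary of exactly one half of $e$. Orient $e$ towards that half. Two distinct edges $e,f$ cannot both point away from a common vertex, since then $X_f^+\subset X_e^-$, and so $h(S)\subset\alpha_e$. Thus either all edges point towards one vertex of $T'$, or they all point towards one end.

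Suppose that they point towards an end, and let $e_1,e_2,\dots$ be a ray converging to it. Let $S_1$ be a sphere that meets $S$ in an H-circle. If $S_1$ defined a different orientation of $T'$, then the two orientations would disagree on $e_i$ for all large $i$. This would give $h(S\cap S_1)\subset\alpha_{e_i}$ for all large $i$. But when $e_i$ and $e_{i+1}$ meet at a page, their circles share at most two points. So $S_1$ and $S$ define the same orientation. Since $T$ is connected, all spheres of $\partial X$ define this orientation. By Corollary \ref{dense}, the closed set $\partial X_{e_1}^+$ is then all of $\partial X'$. This is impossible, because $X_{e_1}^-$ contains a page.

So all edges point towards a vertex $v$. By Lemma \ref{halves}, the intersection of the halves $X_e^+$ over the edges at $v$ is $X_v$. A ray from a point of $X_v$ to a point of $h(S)$ lies in each of these convex sets, and hence $h(S)\subset\partial X_v$. It follows that $X_v$ is a page, and $h(S)=\partial X_v$ by invariance of domain.
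\end{proof}

\subsection{How to measure a book}\label{measure}

Let $B=Y\times\RR$ be a book in $X$, with base vertex $y_0$. Its poles form the intersection of two crossing H-circles in a sphere. By Lemmas \ref{tree} and \ref{page}(1), the same is true of their images. So these images are the poles of a book $B'=Y'\times\RR$ in $X'$. Reversing the factor $\RR$ of $B'$ if necessary, we assume that $h$ takes the positive pole to the positive pole.

By Lemma \ref{poles}, $h_*$ maps $T_B$ onto $T_{B'}$. It therefore gives a bijection $\phi$ between the vertices of $Y$ and the vertices of $Y'$, with $h(\partial\Sigma_y)=\partial\Sigma'_{\phi(y)}$. We take $\phi(y_0)$ as the base vertex of $Y'$, so that
\[
\|\phi(y)\|=\|y\| .
\]
Our aim is to compare $|\phi(y)|$ with $|y|$.

\begin{lemma}\label{shift}
For every vertex $y\neq y_0$ of $Y$ there is an integer $c(y)$ such that
\[
h(M(y,n))=M'(\phi(y),\,n+c(y))\qquad\text{for all } n\in\ZZ .
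\]
\end{lemma}

\begin{proof}
By Lemma \ref{page}(4), the $\gamma_{y,n}$ are exactly the H-circles that separate the poles in $\partial\Sigma_y$. Moreover, $n_1<n_2$ if and only if $\gamma_{y,n_1}$ separates $p^-$ from $\gamma_{y,n_2}$ in this sphere. The same description holds in $\partial\Sigma'_{\phi(y)}$. So $h$ matches the two families of circles by an increasing bijection of $\ZZ$, and such a bijection is a translation. Finally, $h_*$ preserves paths to the base page, and hence $h(\beta_y)=\beta'_{\phi(y)}$.
\end{proof}

We have no control over the shifts $c(y)$. They cancel, however, when two bookmarks in the same page are compared.

\begin{lemma}[Passing to the limit]\label{limit}
For every $\xi\in\partial Y$ there is $\lambda(\xi)\in(0,\infty)$ such that $|y_k|/|\phi(y_k)|\to\lambda(\xi)$ for every sequence of vertices $y_k\to\xi$.
\end{lemma}

\begin{proof}
Let $b\in\{0,1\}$ and put $n_k=\lfloor b|y_k|\rfloor$. By \eqref{slope}, $(y_k,n_k)\to(\xi,b)$. Choose $\zeta_k\in M(y_k,n_k)$. By Lemma \ref{bookmark} and Remark \ref{convergence}, $\zeta_k\to(\xi,b)$, and therefore $h(\zeta_k)\to h(\xi,b)$.

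By Lemma \ref{shift}, $h(\zeta_k)$ belongs to the bookmark at
\[
z_k'=(\phi(y_k),\,n_k+c(y_k))\in B' .
\]
These points leave every bounded set, because $\|\phi(y_k)\|=\|y_k\|\to\infty$. Lemma \ref{bookmark} and Remark \ref{convergence}, now applied in $X'$, give $z'_k\to h(\xi,b)$. In particular $h(\xi,b)\in\partial B'$. This point is not a pole, since $h$ is injective and maps the poles of $B$ onto those of $B'$. By \eqref{slope}, we get $h(\xi,b)=(\xi',g_b)$, where
\[
\xi'=\lim\phi(y_k),\qquad
g_0=\lim\frac{c(y_k)}{|\phi(y_k)|},\qquad
g_1=\lim\frac{\lfloor|y_k|\rfloor+c(y_k)}{|\phi(y_k)|} .
\]
Subtracting, $|y_k|/|\phi(y_k)|\to g_1-g_0$. This number is determined by $h(\xi,0)$ and $h(\xi,1)$, so it does not depend on the sequence. It is non-zero because these two points are distinct.
\end{proof}

\begin{lemma}\label{uniform}
There is $\lambda\in(0,\infty)$ such that
\[
\max_{\|y\|=k}\ \bigl|\,|y|-\lambda|\phi(y)|\,\bigr|=o(k)\qquad\text{as } k\to\infty .
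\]
\end{lemma}

\begin{proof}
Let $\{s,t\}$ be the type of $B$, and put $\mu=\frac12(\diam P_s+\diam P_t)$. The boxes along a geodesic in $Y$ alternate in type, so $|y|\le\mu(\|y\|+1)$. Given $\xi\in\partial Y$, follow $[y_0,\xi)$ through $k$ boxes, and then continue through $k^2$ further boxes along their long diagonals. The resulting vertices $y_k$ converge to $\xi$ and satisfy $|y_k|/\|y_k\|\to\mu$. Hence
\[
\limsup_{y\to\xi}\frac{|y|}{\|y\|}=\mu\qquad\text{for every }\xi\in\partial Y .
\]
The same holds in $Y'$, with a constant $\mu'$. Since $\phi$ comes from an isomorphism of trees, it extends to a homeomorphism of their end compactifications. So $\limsup_{y\to\xi}|\phi(y)|/\|y\|=\mu'$.

By Lemma \ref{limit}, it follows that $\lambda(\xi)=\mu/\mu'$ for all $\xi$. Call this number $\lambda$. As $Y\cup\partial Y$ is compact, $|y|/|\phi(y)|\to\lambda$ along every sequence of vertices with $\|y\|\to\infty$. The lemma now follows from the bound $|\phi(y)|\le\mu'(\|y\|+1)$.
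\end{proof}

\subsection{What have we measured?}\label{decode}

\begin{definition}
Let $\Spec_s$ be the multiset of distances from a vertex of the box $P_s$ to its other vertices. It does not depend on the vertex. The \emph{spectrum} of a book $B$ of type $\{s,t\}$ is the multiset $\Spec(B)$ of all sums of an element of $\Spec_s$ and an element of $\Spec_t$.
\end{definition}

\begin{lemma}\label{spectrum}
For $B$, $B'$ and $\lambda$ as above, $\Spec(B)=\lambda\,\Spec(B')$.
\end{lemma}

\begin{proof}
For $x\in\RR$ put $Z_B(x)=\sum_{\delta\in\Spec(B)}e^{x\delta}$. A vertex $y$ with $\|y\|=2k>0$ is specified by the type of the first box of $[y_0,y]$, together with a choice, in each of the $2k$ boxes, of an exit vertex different from the entry vertex. The number $|y|$ is the sum of the distances travelled in these boxes. Since $\phi$ is a bijection that preserves $\|\cdot\|$, we obtain
\[
\sum_{\|y\|=2k}e^{x|y|}=2Z_B(x)^k
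\qquad\text{and}\qquad
\sum_{\|y\|=2k}e^{x\lambda|\phi(y)|}=2Z_{B'}(\lambda x)^k .
\]
For fixed $x$, the ratio of the two sums is $e^{o(k)}$ by Lemma \ref{uniform}. Hence $Z_B(x)=Z_{B'}(\lambda x)$ for all $x$. The functions $x\mapsto e^{x\delta}$ are linearly independent, so the two multisets agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
Suppose that $h:\partial X_\ell\to\partial X_{\ell'}$ is a homeomorphism. Let $q=2^m-1\ge3$, and list the elements of $\Spec_{s_0}$ as $d_1\le\dots\le d_q$. Their squares are the sums $\sum_{i\in J}\ell_i^2$ over the non-empty subsets $J\subset\{1,\dots,m\}$. Define $d'_1\le\dots\le d'_q$ from $\ell'$ in the same way.

Take a book $B$ whose type contains $s_0$. Its spectrum consists of the $q$ numbers $1+d_i$. The spectrum of a book whose type does not contain $s_0$ has only one element. So by Lemma \ref{spectrum}, the type of $B'$ contains $s_0$, and
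\[
1+d_i=\lambda(1+d_i')\qquad\text{for all } i .
\]

We claim that $\lambda=1$. Put $a_i=\lambda d'_i$, so that $d_i-a_i=\lambda-1$ for all $i$. Since $d_1=\ell_1$ and $d_{q-1}^2=\ell_2^2+\dots+\ell_m^2$, and similarly for $\ell'$, we have
\[
d_1^2+d_{q-1}^2=d_q^2\qquad\text{and}\qquad a_1^2+a_{q-1}^2=a_q^2 .
\]
Subtracting these equations gives
\[
(\lambda-1)\bigl[(d_1+d_{q-1}-d_q)+(a_1+a_{q-1}-a_q)\bigr]=0 .
\]
Both terms in the square brackets are positive, by the triangle inequality in a right triangle. This proves the claim, and so $d_i=d_i'$ for all $i$.

Finally, the multiset $\{d_1^2,\dots,d_q^2\}$ determines $\ell$. Its least element is $\ell_1^2$. Inductively, $\ell_{j+1}^2$ is the least element that remains after removing the sums over the non-empty subsets of $\{1,\dots,j\}$. Thus $\ell=\ell'$. The converse is trivial.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{finish}

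Let $\Delta$ be a finite simplicial graph. A \emph{virtual factor separator} is a pair of vertex sets $Q_0\subset Q$ such that:
\begin{itemize}
\item $\Delta-Q$ is disconnected;
\item every vertex of $Q-Q_0$ is adjacent to all other vertices of $Q$;
\item there are two non-adjacent vertices outside $Q_0$, each adjacent to all of $Q_0$.
\end{itemize}
We use the following part of the main theorem of \cite{CM}, stated in terms of the graph. An induced octahedron in $\Delta$ corresponds to a special subgroup $(\ZZ_2*\ZZ_2)^3$.

\begin{theorem}[Camp--Mihalik {\cite[Theorem 1.1]{CM}}]\label{campmihalik}
Suppose that $\RACG(\Delta)$ is one-ended, and that $\Delta$ has no induced octahedron and no pair of non-adjacent vertices that are both adjacent to all other vertices. If $\Delta$ has no virtual factor separator, then every CAT(0) space on which $\RACG(\Delta)$ acts geometrically has locally connected boundary.
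\end{theorem}

The icosahedral graph $\Gamma$ has no induced 4-cycle, and each of its 3-cycles bounds a face. Call an induced cycle of $\Gamma$ \emph{long} if it has length at least $5$.

\begin{lemma}\label{graph}
The graph $\Delta_m$ has the following properties.
\begin{enumerate}
\item Every set of vertices that separates $\Delta_m$ contains a long cycle.
\item The vertices adjacent to all vertices of a given long cycle are pairwise adjacent.
\item There is no induced octahedron.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $Q$ contains no long cycle. In the full subcomplex of the icosahedral 2-sphere spanned by $Q\cap I$, every induced cycle bounds a triangle. So this subcomplex has trivial first homology, and its complement is connected by Alexander duality. The complement deformation retracts to the full subcomplex spanned by $I-Q$, and thus $\Gamma-Q$ is connected. Since $Q$ contains no $\Link(s)$, every vertex of every $R_s$ has a neighbor in $\Gamma-Q$. Hence $\Delta_m-Q$ is connected.

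(2) If a vertex of $\{s\}\cup R_s$ is adjacent to all of a long cycle, then the cycle lies in $\Star(s)$, and so it equals $\Link(s)$. This determines $s$, and $\{s\}\cup R_s$ is a clique.

(3) The neighbors of any vertex of an octahedron span an induced 4-cycle. The neighbors of a vertex of $R_s$ span the join of a 5-cycle with a clique, which has no induced 4-cycle. So an induced octahedron would lie in $\Gamma$, which is impossible.
\end{proof}

Now let $W=W_2$. It has $12+11+2=25$ generators. Vertices in different cliques $R_s$ are not adjacent, and each vertex of $I$ is non-adjacent to some $R_s$. So the complement of $\Delta_2$ is connected, and $W$ is irreducible. By Lemma \ref{graph}(1), $\Delta_2$ is connected and no clique separates it. As it is not complete, $W$ is one-ended \cite[Section 8.7]{Dav}.

\paragraph{Step 1. Local connectivity.}
We check the remaining hypotheses of Theorem \ref{campmihalik}. Octahedra are excluded by Lemma \ref{graph}(3). Suppose that two non-adjacent vertices are adjacent to all others. Neither lies on the long cycle $\Link(s_0)$, since each vertex of this cycle has two non-neighbors. So both are adjacent to the whole cycle, contrary to Lemma \ref{graph}(2).

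Suppose that $Q_0\subset Q$ is a virtual factor separator. By Lemma \ref{graph}(1), $Q$ contains a long cycle. No vertex of this cycle is adjacent to all other vertices of $Q$, so the cycle lies in $Q_0$. This again contradicts Lemma \ref{graph}(2). Therefore every boundary of $W$ is locally connected.

\paragraph{Step 2. Small splittings.}
Let $G\le W$ have finite index, and let $G$ act without inversions on a simplicial tree with small edge stabilizers. We show that it fixes a vertex.

The stabilizer in $G$ of a page is a hyperbolic group whose boundary is a 2-sphere. Its small subgroups are virtually cyclic. It does not split over any of them, since its boundary is connected and has no local cut point \cite{Bow}. So it fixes a vertex of the tree. It is not small, so it fixes no edge, and the fixed vertex is unique.

If two pages are adjacent to a common binding, then their stabilizers share a finite index subgroup of a conjugate of some $K_s$. This subgroup is not small, so the two fixed vertices are equal. As $T$ is connected, all pages give the same vertex. Since $G$ permutes the pages, it fixes this vertex.

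\paragraph{Step 3. Different boundaries.}
The group $W$ acts geometrically on $X_{(1,k)}$ for every real $k\ge1$. By Theorem \ref{classification}, the boundaries of these spaces are pairwise non-homeomorphic. When $k$ is an integer, subdivide each box of $X_{(1,k)}$ into unit cubes. This does not change the metric, and it makes $X_{(1,k)}$ a CAT(0) cube complex on which $W$ acts by cubical automorphisms. \qed

\end{document}
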